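\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The total variation profile]{A universal lower bound for the total variation profile of Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The total variation profile of a Markov chain on a graph is the largest total variation distance, at time $n$, between two copies of the chain started at adjacent vertices. On $\mathbb{Z}$ it has order $n^{-1/2}$. Whether a faster decay is possible has been an open question even for random walks on infinite groups. We show that the profile exceeds $1/(300\sqrt n)$ at every time $n$, for every nearest-neighbor chain on every connected graph of infinite diameter. No reversibility, homogeneity or bound on the degrees is assumed. We also find the optimal asymptotic constant, which is that of $\mathbb{Z}$. For finite chains, the lower bound holds up to the relaxation time.
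\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected graph on a finite or countable set $\mathcal{S}$ with at least two vertices. We write $x\sim y$ for adjacency, $\dist$ for the graph distance and $B(x,r)$ for the closed ball. By a Markov chain on $G$, we mean a chain $(X_k)_{k\ge0}$ whose transition matrix $P$ satisfies
\[
 P(x,y)=0\quad\text{unless}\quad y=x\ \text{ or }\ y\sim x.
\]
The basic example is the $\alpha$-lazy random walk on a locally finite graph, which stays put with probability $\alpha\in(0,1)$ and otherwise moves to a uniformly chosen neighbor.

To measure how fast the chain forgets a small change of its starting point, set
\[
 d_n(x,y)=\|P^n(x,\cdot)-P^n(y,\cdot)\|_{\mathrm{TV}}=\sup_{0\le f\le1}|P^nf(x)-P^nf(y)|.
\]
The \emph{total variation profile} is
\[
 \varepsilon(n)=\sup_{x\sim y}d_n(x,y).
\]
Both quantities are non-increasing in $n$. For the $\alpha$-lazy walk on $\mathbb{Z}$ with $\alpha\ge1/3$, the law $P^n(0,\cdot)$ is symmetric and unimodal, so that
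\begin{equation}\label{eq-Z}
 \varepsilon(n)=P^n(0,0)=\frac{1+o(1)}{\sqrt{2\pi(1-\alpha)n}}.
\end{equation}

Upper bounds on the profile carry geometric information. For lazy walks on Cayley graphs, $\varepsilon(n)\ra0$ is equivalent to the Liouville property \cite{KV83}. In \cite{MS23}, M\"unch and Salez proved that $\varepsilon(n)=O(n^{-1/2})$ for lazy walks on bounded degree graphs of non-negative Ollivier curvature. In \cite{HL24}, Hutchcroft and Lopez bounded the isoperimetric profile of a graph in terms of the decay of $\varepsilon(n)$.

This article concerns the opposite question: can an infinite graph have a profile that decays faster than that of $\mathbb{Z}$? Chains started at distance $2n+1$ have disjoint supports at time $n$, which gives only $\varepsilon(n)\ge1/(2n+1)$. More generally, $\varepsilon(n)$ is at least of the order of the reciprocal of the largest expected displacement. This yields the order $n^{-1/2}$ when the walk is diffusive, and less when it is faster. On a group, a Lipschitz harmonic function and Azuma's inequality give the order $(n\log n)^{-1/2}$. The closest earlier work is that of Gournay \cite{G26}, who treats large classes of groups under hypotheses on speed, entropy or isoperimetry. The question is left open there for certain groups of intermediate growth with superdiffusive speed and small entropy.

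Our first theorem answers the question for all groups, and in fact for all Markov chains on graphs.

\begin{thm}\label{t-main}
Let $P$ be a Markov chain on $G$, let $n\ge1$ and set $R_n=13n\log_2(2n)$. If $o\in\mathcal{S}$ and $B(o,R_n)\ne\mathcal{S}$, then there are adjacent vertices $x,y\in B(o,R_n)$ such that
\[
 d_n(x,y)>\frac{1}{300\sqrt n}.
\]
In particular, if $G$ has infinite diameter, then $\varepsilon(n)>1/(300\sqrt n)$ for all $n\ge1$.
\end{thm}

The edge has to depend on $n$, and $R_n$ cannot be replaced by $o(n)$; see Example \ref{ex-drift}. The theorem rests on a dichotomy. Once the profile falls below the threshold at a single time, it decays exponentially from then on. Here and below, $\Lip(g)=\sup_{x\sim y}|g(x)-g(y)|$.

\begin{thm}\label{t-dichotomy}
Let $P$ be a Markov chain on $G$ and suppose that $\varepsilon(n)\le1/(300\sqrt n)$ for some $n\ge1$.
\begin{itemize}
\item[(1)] For all $k\ge1$ and all Lipschitz functions $g$,
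\[
 \varepsilon(kn)\le2^{-k},\qquad \Lip(P^{kn}g)\le n2^{-k-2}\Lip(g).
\]
\item[(2)] The diameter $D$ of $G$ is at most $3n\log_2(2n)$.
\item[(3)] If $\mathcal{S}$ is finite, then every eigenvalue $\beta\ne1$ of $P$ satisfies $|\beta|\le2^{-1/n}$. The total variation mixing time at precision $\delta\in(0,1)$ is at most $n\lceil\log_2(D/\delta)\rceil$.
\end{itemize}
\end{thm}

By (3), a finite chain obeys the lower bound of Theorem \ref{t-main} as long as $|\beta|^n>1/2$ for some eigenvalue $\beta\neq1$, that is, up to the order of its relaxation time.

The constant $1/300$ has not been optimized. As $n\ra\infty$, the best constant can be identified.

\begin{thm}\label{t-sharp}
Let $P$ be a Markov chain on a graph of infinite diameter, with $P(x,x)\ge\alpha$ for all $x$, where $\alpha\in[0,1)$. Then
\begin{equation}\label{eq-sharp}
 \limsup_{n\ra\infty}\sqrt n\,\varepsilon(n)\ge\frac1{\sqrt{2\pi(1-\alpha)}}.
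\end{equation}
The upper limit can be replaced by the lower limit in each of the following cases.
\begin{itemize}
\item[(1)] $\varepsilon(n)=O(n^{-1/2})$.
\item[(2)] $P$ is the $\alpha$-lazy walk on an infinite, locally finite, vertex-transitive graph.
\end{itemize}
\end{thm}

In view of (\ref{eq-Z}), the integer line minimizes the profile of the usual lazy walk among all infinite transitive graphs, to first order. We do not know whether (\ref{eq-sharp}) holds with the lower limit for every chain, or whether the logarithm in $R_n$ is needed.

The main difficulty is to obtain a bound at a prescribed time. A profile of size $n^{-1/2}$ describes events of that probability, and unbounded test functions take atypical values on such events. This is the source of the logarithm mentioned above. We therefore follow the variance of $P^kg$ over $n$ steps rather than its gradient. At the level of variances, the test function can be truncated at a bounded number of standard deviations, and no logarithm appears.

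Section \ref{s-contraction} contains this argument and the proofs of Theorems \ref{t-main} and \ref{t-dichotomy}. Theorem \ref{t-sharp} is proved in Section \ref{s-sharp}. Section \ref{s-examples} gives two examples that show the limits of the results.

\section{Contraction of local variances}\label{s-contraction}

Throughout this section, the time $n$ is fixed. We write $\E_x$ and $\Var_x$ for the expectation and the variance when $X_0=x$. If $g$ is Lipschitz, then
\begin{equation}\label{eq-speed}
 |P^kg-g|\le k\Lip(g),
\end{equation}
so $P^kg$ is well defined and again Lipschitz.

\begin{defn}
For a Lipschitz function $g$ and $x\in\mathcal{S}$, set
\[
 \sigma_x(g)=\max_{0\le j\le n}\big(\Var_x g(X_j)\big)^{1/2},\qquad \sigma(g)=\sup_{x\in\mathcal{S}}\sigma_x(g).
\]
An edge $y\sim z$ is called \emph{small} if $d_n(y,z)\le1/(300\sqrt n)$.
\end{defn}

Note that $\sigma(g)\le n\Lip(g)<\infty$. The following estimate is the core of the article.

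\begin{prop}\label{p-contraction}
If every edge in $B(x,n)$ is small, then, for every Lipschitz function $g$,
\begin{equation}\label{eq-contraction}
 \sigma_x(P^ng)^2\le\frac4{25}\left(\sup_{y\in B(x,2n)}\sigma_y(g)^2+\sup_{y\in B(x,n)}\sigma_y(P^ng)^2\right).
\end{equation}
\end{prop}

Its proof uses a standard comparison of means.

\begin{lem}\label{l-means}
Let $\mu,\nu$ be probabilities with $\|\mu-\nu\|_{\mathrm{TV}}\le\tau<1$. If $g$ has variance at most $s^2$ under both, then $|\mu(g)-\nu(g)|\le2s\sqrt{\tau/(1-\tau)}$.
\end{lem}
\begin{proof}
Couple random variables $Y,Z$ with laws $\mu,\nu$ so that $A=\{Y=Z\}$ has probability $p\ge1-\tau$. By the Cauchy--Schwarz inequality,
\[
 \big|\E[g(Y)\mid A]-\mu(g)\big|=\frac{|\operatorname{Cov}(g(Y),\mathbf{1}_A)|}{p}\le s\sqrt{\frac{1-p}{p}}.
\]
The same bound holds for $Z$ and $\nu$, and the two conditional expectations are equal.
\end{proof}

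Since $2/\sqrt{299}<1/8$, the lemma shows that every small edge $y\sim z$ satisfies
\begin{equation}\label{eq-edge}
 |P^ng(y)-P^ng(z)|\le\tfrac18\max\{\sigma_y(g),\sigma_z(g)\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p-contraction}]
If the sum in parentheses in (\ref{eq-contraction}) vanishes, then so does the left side. Otherwise we rescale $g$ so that this sum equals $1$. For $y\in B(x,n)$ and $n\le i\le2n$, conditioning on $X_{i-n}$ gives
\begin{equation}\label{eq-var}
 \Var_yg(X_i)\le\E_y\big[\sigma_{X_{i-n}}(g)^2\big]+\Var_y\big(P^ng(X_{i-n})\big)\le1.
\end{equation}
Fix $j\le n$, start the chain at $x$ and consider the martingale
\[
 M_k=P^{n+j-k}g(X_k),\qquad0\le k\le j.
\]
As $M_j=P^ng(X_j)$, it suffices to show that $\|M_j-M_0\|_2\le2/5$.

We first bound the jumps of $M$. For $k<j$, put $i=n+j-k-1\ge n$. Then $M_k$ is an average of the values $P^ig(y)$ over the vertices $y$ with $P(X_k,y)>0$, and $M_{k+1}$ is one of these values. Any two such vertices $y,z$ are joined through $X_k$ by at most two edges in $B(x,n)$, so $d_i(y,z)\le1/150$. By (\ref{eq-var}) and Lemma \ref{l-means},
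\begin{equation}\label{eq-jump}
 |M_{k+1}-M_k|\le2/\sqrt{149}<1/4.
\end{equation}

Next, define stopping times by $T_0=0$ and
\[
 T_{l+1}=\min\{k:\ T_l<k\le j,\ |M_k-M_{T_l}|\ge1/4\},
\]
with $\min\emptyset=\infty$. Let $(\mathcal{F}_k)$ be the filtration of the chain. We claim that
\begin{equation}\label{eq-exit}
 \PP(T_{l+1}<\infty\mid\mathcal{F}_{T_l})\le1/16\quad\text{on }\{T_l<\infty\}.
\end{equation}
Condition on $\mathcal{F}_{T_l}$ and set $c=M_{T_l}$ and $T=\min\{T_{l+1},j\}$. Let $f$ be the truncation of $g$ to the interval $[c-9/2,c+9/2]$, and let
\[
 N_k=P^{n+j-k}f(X_k),\qquad T_l\le k\le j.
\]
Under the conditional law, $N$ is a martingale. For $T_l\le k\le T$, (\ref{eq-jump}) gives $|M_k-c|\le1/2$. Hence, pointwise on $\mathcal{S}$,
\[
 |g-f|\le(|g-M_k|-4)_+\le(g-M_k)^2/16.
\]
Integrating against $P^{n+j-k}(X_k,\cdot)$ and using (\ref{eq-var}), we get $|N_k-M_k|\le1/16$ for these $k$. Therefore $T_{l+1}<\infty$ forces $|N_T-N_{T_l}|\ge1/8$.

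On the other hand, $f$ takes values in an interval of length $9$. With $i=n+j-k-1$ as above,
\[
 \Var(N_{k+1}\mid\mathcal{F}_k)\le\sum_yP(X_k,y)\big(P^if(y)-P^if(X_k)\big)^2\le\frac{81}{300^2n}.
\]
There are at most $n$ steps, so $N_T-N_{T_l}$ has conditional second moment at most $81/300^2$. By Chebyshev's inequality, the probability in (\ref{eq-exit}) is at most $64\cdot81/300^2<1/16$. This proves the claim.

We conclude by iteration, as in the proof of the John--Nirenberg inequality. Let $J$ be the number of $l\ge1$ with $T_l<\infty$. By (\ref{eq-exit}), $\PP(J\ge l)\le16^{-l}$, so
\[
 \E J^2\le\sum_{l\ge1}(2l-1)16^{-l}=\frac{17}{225}.
\]
By (\ref{eq-jump}), $|M_j-M_0|\le J/2+1/4$. Thus $\|M_j-M_0\|_2\le\sqrt{17}/30+1/4<2/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-dichotomy}]
All edges are small. Taking the supremum over $x$ in (\ref{eq-contraction}) and using $\sigma(P^ng)<\infty$, we obtain $\sigma(P^ng)^2\le\frac4{21}\sigma(g)^2$. In particular, $\sigma(P^ng)\le\sigma(g)/2$. Together with (\ref{eq-edge}), this yields
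\[
 \Lip(P^{kn}g)\le\tfrac18\,\sigma(P^{(k-1)n}g)\le2^{-k-2}\sigma(g),\qquad k\ge1.
\]
Part (1) follows, since $\sigma(g)\le n\Lip(g)$ in general and $\sigma(g)\le1$ when $0\le g\le1$.

For (2), we argue as in Ollivier's Bonnet--Myers theorem \cite{O09}. Let $o,z\in\mathcal{S}$, $g=\dist(o,\cdot)$ and $k=\lfloor\log_2(2n)\rfloor$. By (1), $\Lip(P^{kn}g)\le1/4$. By (\ref{eq-speed}),
\[
 \dist(o,z)-2kn\le P^{kn}g(z)-P^{kn}g(o)\le\dist(o,z)/4.
\]
Hence $\dist(o,z)\le8kn/3$.

For (3), an eigenfunction $\phi$ with eigenvalue $\beta\ne1$ is not constant. Choose $x\sim y$ with $\phi(x)\ne\phi(y)$. Then
\[
 |\beta|^{kn}|\phi(x)-\phi(y)|\le2\|\phi\|_\infty2^{-k}\qquad\text{for all }k\ge1,
\]
so $|\beta|^n\le1/2$. Finally, the triangle inequality gives $d_{kn}(x,y)\le D2^{-k}$ for all $x,y\in\mathcal{S}$. Averaging over $y$ with respect to a stationary distribution gives the bound on the mixing time.
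\end{proof}

To prove Theorem \ref{t-main}, we run the same iteration on shrinking balls.

\begin{proof}[Proof of Theorem \ref{t-main}]
Set
\[
 l=\lceil\log_2n\rceil,\quad L=2l,\quad m=(L+1)n,\quad r=3m+2Ln.
\]
Then $r=(10l+3)n\le R_n$. Suppose, for a contradiction, that every edge in $B(o,r)$ is small. Let $g=\dist(o,\cdot)$ and define
\[
 b_i=\max_{i\le k\le L}\ \sup_{x\in B(o,r-2in)}\sigma_x(P^{kn}g)^2,\qquad0\le i\le L.
\]
For the chain started at $x$, (\ref{eq-speed}) gives $|P^{kn}g(X_j)-g(x)|\le m$ whenever $k\le L$ and $j\le n$. Thus $b_0\le m^2$.

Let $i<k\le L$ and $x\in B(o,r-2(i+1)n)$. When Proposition \ref{p-contraction} is applied to $P^{(k-1)n}g$ at $x$, both suprema in (\ref{eq-contraction}) are at most $b_i$. Hence $b_{i+1}\le\frac8{25}b_i$. As $n\le2^l$, it follows that
\[
 \sqrt{b_L}\le m(8/25)^l\le(2l+1)(16/25)^l<2.1,
\]
where the last expression is largest at $l=2$.

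By (\ref{eq-edge}), the function $P^mg$ now changes by less than $1/3$ along every edge in $B(o,3m)$. Since $B(o,R_n)\ne\mathcal{S}$, there is a vertex $z$ with $\dist(o,z)=3m$. Summing along a geodesic gives $P^mg(z)-P^mg(o)<m$. But (\ref{eq-speed}) gives $P^mg(z)\ge2m$ and $P^mg(o)\le m$, a contradiction.
\end{proof}

\section{The optimal asymptotic constant}\label{s-sharp}

In this section, we construct martingales of the chain that converge to Brownian motion, and we test the profile against their signs. We use the martingale functional central limit theorem in the following form; see \cite[Section 18]{B99}.

\smallskip
\emph{Let $(\xi_{n,i})_{i\ge 1}$ be martingale differences for each $n$, and let $k_n\ra\infty$ and $\tau>0$. Suppose that, for each $t\le\tau$, the conditional variances of the $\xi_{n,i}$ with $i\le tk_n$ have a sum tending to $t$, and their conditional fourth moments have a sum tending to $0$, in probability. Then $(\sum_{i\le tk_n}\xi_{n,i})_{t\le\tau}$ converges in distribution to a standard Brownian motion $(B_t)_{t\le\tau}$.}
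\smallskip

\begin{lem}\label{l-test}
Assume that $P(x,x)\ge\alpha$ for all $x$. Fix $a\in(0,1)$ and $v>0$, and write $m=\lfloor an\rfloor$. Suppose that, for each large $n$, there are a starting point and functions $u_0,\dots,u_{m+n}$ on $\mathcal{S}$ such that $M_k=u_k(X_k)$ is a martingale with $M_0=0$. Suppose further that, as $n\ra\infty$,
\[
 \frac{\E M_m^2}{vn}\ra a,\qquad\frac{(M_m,M_{m+n})}{\sqrt{vn}}\ra(B_a,B_{a+1})\quad\text{in distribution}.
\]
Then $\liminf_n\sqrt n\,\varepsilon(n)\ge\big(2\pi(1-\alpha)(1+a)\big)^{-1/2}$.
\end{lem}
\begin{proof}
Let $f$ be the indicator of $\{u_{m+n}>0\}$ and let $N_k=P^{m+n-k}f(X_k)$. For $k<m$, we have $i:=m+n-k-1\ge n$ and
\[
 \Var(N_{k+1}\mid X_k)\le\sum_yP(X_k,y)\big(P^if(y)-P^if(X_k)\big)^2\le(1-\alpha)\varepsilon(n)^2.
\]
Hence $\Var N_m\le m(1-\alpha)\varepsilon(n)^2$, and
\[
 \E\big[M_m\mathbf{1}_{\{M_{m+n}>0\}}\big]=\operatorname{Cov}(M_m,N_m)\le\big(m(1-\alpha)\,\E M_m^2\big)^{1/2}\varepsilon(n).
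\]
Divide both sides by $\sqrt{vn}$. The right side becomes $(a+o(1))\sqrt{(1-\alpha)n}\,\varepsilon(n)$. Since $M_m/\sqrt{vn}$ is bounded in $L^2$, the left side converges to
\[
 \E\big[B_a\mathbf{1}_{\{B_{a+1}>0\}}\big]=\frac{a}{\sqrt{2\pi(1+a)}}.\qedhere
\]
\end{proof}

\subsection{General chains}

If $\sqrt n\,\varepsilon(n)$ is unbounded, then (\ref{eq-sharp}) is trivial. So (\ref{eq-sharp}) follows from case (1) of Theorem \ref{t-sharp}. We treat that case by first finding martingales whose variance grows linearly.

Call a sequence of functions $h_0,\dots,h_N$ \emph{admissible} if $\Lip(h_k)\le1$ for all $k\le N$ and $Ph_{k+1}=h_k$ for all $k<N$. For such a sequence, put
\[
 W_N(s)=\sup\{\Var_xh_{k+j}(X_j):\ x\in\mathcal{S},\ 0\le j\le s,\ 0\le k\le N-j\}.
\]
The function $W_N$ is non-decreasing, and it is subadditive by the Markov property. Also $W_N(1)\le1$, so $W_N(s)\le s$.

\begin{lem}\label{l-linear}
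Suppose that $G$ has infinite diameter and $\varepsilon(n)=O(n^{-1/2})$. Then there is $c>0$ such that, for every large $N$, some admissible sequence satisfies $W_N(N)\ge cN$.
\end{lem}
\begin{proof}
Let $g=\dist(o,\cdot)$ and $\ell_j=\Lip(P^jg)$. Since $g$ is unbounded, (\ref{eq-speed}) implies $1\le\ell_j<\infty$. There is $i\ge0$ such that
\[
 \ell_{i+N}\ge\tfrac12\ell,\qquad\text{where }\ell=\max_{i\le j\le i+N}\ell_j.
\]
Indeed, otherwise every $\ell_j$ with $j\ge N$ would be less than half the maximum of the $N$ terms before it, which would force $\ell_j\ra0$. The functions $h_k=P^{i+N-k}g/\ell$ are admissible, and there is an edge $x\sim y$ with $h_0(x)-h_0(y)\ge1/3$.

Let $\nu_k=P^k(x,\cdot)-P^k(y,\cdot)$. By assumption, $\|\nu_k\|_1\le A/\sqrt{k+1}$ for all $k\ge0$, with a constant $A\ge1$ that does not depend on the edge. Define
\[
 Q_k=\sum_z\big(h_k(z)-h_0(x)\big)^2|\nu_k(z)|.
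\]
Then $Q_0\le1$. Since $|\nu_{k+j}|\le|\nu_k|P^j$ and $P^jh_{k+j}=h_k$, we have
\[
 Q_{k+j}\le Q_k+\|\nu_k\|_1W_N(j).
\]
Apply this with $j=1$ up to time $k=\lfloor\eta N\rfloor$, and then once with $j=N-k$. This gives
\[
 Q_N\le1+2A\sqrt{\eta N}+\frac{A\,W_N(N)}{\sqrt{\eta N}},\qquad0<\eta<1.
\]
The signed measure $\nu_N$ has total mass zero and $\nu_N(h_N)=h_0(x)-h_0(y)$. By the Cauchy--Schwarz inequality,
\[
 \frac19\le\|\nu_N\|_1Q_N\le\frac A{\sqrt N}+2A^2\sqrt\eta+\frac{A^2}{\sqrt\eta}\cdot\frac{W_N(N)}N.
\]
Choosing $\eta$ with $2A^2\sqrt\eta=1/18$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sharp}, case (1)]
For the sequences of Lemma \ref{l-linear}, subadditivity gives $cs/2\le W_N(s)\le s$ for $1\le s\le N$. Pass to a subsequence along which $W_N(s)$ converges for every $s$, and call the limit $W(s)$. The function $W$ is subadditive, so
\[
 v:=\lim_{s\ra\infty}W(s)/s=\inf_{s\ge1}W(s)/s\ge c/2.
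\]

Given $n$, choose $N$ with $|W_N(s)-W(s)|\le1$ for all $s\le2n$. Then choose $x,k,j$ as in the definition of $W_N(2n)$ such that
\[
 \Var_xh_{k+j}(X_j)\ge2vn-2.
\]
Start the chain at $x$ and let $M_i=h_{k+i}(X_i)-h_k(x)$ for $0\le i\le j$. This is a martingale whose increments are bounded by $2$.

Cut $[0,j]$ into blocks of length $s=\lfloor\sqrt n\rfloor$ and discard the last incomplete block. Let $V_1,V_2,\dots$ be the variances of the increments of $M$ over the blocks, each conditioned on the past. There are at most $2n/s$ blocks, and
\[
 V_i\le W(s)+1=(v+o(1))s,\qquad\sum_i\E V_i\ge2vn-2-s.
\]
It follows that the number of blocks is $(2+o(1))n/s$ and that
\[
 \E\sum_i|V_i-vs|=o(n).
\]
By Azuma's inequality, each block increment has conditional fourth moment $O(s^2)$. These moments add up to $O(ns)=o(n^2)$.

The central limit theorem therefore applies to the block increments divided by $\sqrt{vn}$, with $k_n=n/s$ and any $\tau<2$. Rounding a time to the end of a block changes $M$ by at most $\sqrt s$ in $L^2$. So the hypotheses of Lemma \ref{l-test} hold for every $a\in(0,1)$, and it remains to let $a\ra0$.
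\end{proof}

\subsection{Transitive graphs}

In case (2), the profile may be much larger than $n^{-1/2}$ at some times, and Lemma \ref{l-linear} is not available. We use instead the following form of the Mok--Korevaar--Schoen theorem, due to Lee and Peres \cite[Section 3]{LP13}.

\smallskip
\emph{Let $G$ be an infinite, connected, locally finite, amenable transitive graph. Then there is a non-constant map $\Psi$ from $\mathcal{S}$ to a real Hilbert space that is harmonic for simple random walk and satisfies $\|\Psi(\gamma x)-\Psi(\gamma y)\|=\|\Psi(x)-\Psi(y)\|$ for all $x,y$ and all automorphisms $\gamma$.}
\smallskip

Central limit theorems for such maps on groups were studied by Erschler and Ozawa \cite{EO18}. We need only a scalar version, which is obtained by a Gaussian projection.

\begin{proof}[Proof of Theorem \ref{t-sharp}, case (2)]
As $\varepsilon(n)$ is non-increasing, we may assume that $\varepsilon(n)\ra0$. We first check that $G$ is amenable. Start the walk at $o$ and let $H_n$ be the entropy of $X_n$. By transitivity, $H_{n+1}-H_n$ is the mutual information of $X_1$ and $X_{n+1}$. For each of the finitely many $y$ with $P(o,y)>0$, the density of $P^n(y,\cdot)$ with respect to $P^{n+1}(o,\cdot)$ is at most $1/P(o,y)$, and its $L^1$-distance from $1$ tends to zero. Hence $H_{n+1}-H_n\ra0$. If $\rho$ is the norm of $P$ on $\ell^2(\mathcal{S})$, then $P^n(o,z)\le\rho^n$ and so $H_n\ge n\log(1/\rho)$. Thus $\rho=1$, and $G$ is amenable by Kesten's criterion.

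Let $\Psi$ be as above. Let $h$ be a centered Gaussian field on $\mathcal{S}$, independent of the walk, with
\[
 h(o)=0,\qquad\E(h(x)-h(y))^2=\|\Psi(x)-\Psi(y)\|^2.
\]
Almost surely $Ph=h$, and the law of the increments of $h$ is invariant under automorphisms. For $p\in\{2,4\}$, put
\[
 \Gamma_p(x)=\sum_yP(x,y)|h(y)-h(x)|^p.
\]
The sequence $(\Gamma_p(X_k))_{k\ge0}$ is stationary and has all moments. By Birkhoff's theorem, its averages converge almost surely to a finite limit, and by the maximal inequality their supremum is in $L^2$. Let $v$ be the limit for $p=2$. Then $\E v=\E\Gamma_2(o)>0$, because $\Psi$ is not constant.

The variable $v$ depends only on $h$. To see this, let $Z_k=\E[v\mid h,X_0,\dots,X_k]$. Since $v$ is unchanged by a time shift, $Z_k$ is the conditional mean of $v$, given $h$, for a walk started at $X_k$. By invariance, all the $Z_k$ have the same law. A martingale with constant finite second moment is constant, so $v=\lim_kZ_k=Z_0$.

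We may therefore fix a harmonic realization $h$ with $v>0$ such that, for the walk started at $o$,
\[
 \frac1n\sum_{k<n}\Gamma_2(X_k)\ra v\quad\text{a.s. and in }L^1,\qquad\frac1{n^2}\sum_{k<n}\Gamma_4(X_k)\ra0\quad\text{a.s.}
\]
By the central limit theorem, $M_k=h(X_k)$ satisfies the hypotheses of Lemma \ref{l-test} for every $a\in(0,1)$. Letting $a\ra0$ completes the proof.
\end{proof}

\section{Examples}\label{s-examples}

The first example shows that the radius in Theorem \ref{t-main} is optimal up to the logarithm, and that a fixed edge need not obey any polynomial lower bound.

\begin{ex}\label{ex-drift}
On $\{0,1,2,\dots\}$, let $P(x,x+1)=1/4$ and $P(x,\max\{x-1,0\})=3/4$. Drive the chains started at $x$ and $x+1$ by the same steps. They have met by the time the upper one reaches $0$. The drift away from $0$ is $-1/2$, so Hoeffding's inequality gives $d_n(x,x+1)\le e^{-n/32}$ whenever $x+1\le n/4$.
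\end{ex}

The second example shows that the orders of both bounds in Theorem \ref{t-dichotomy}(3) can be attained at once.

\begin{ex}
Consider the lazy Ehrenfest chain on the path $\{0,\dots,d\}$. It counts the ones in a string of $d$ bits, where each step replaces a uniformly chosen bit by a fair bit. Represent adjacent states by strings that differ in one position, and condition on the positions chosen in the first $n$ steps.

If the differing position has been chosen, the two conditional laws agree. This fails with probability at most $e^{-n/d}$. In that case the laws differ by a unit shift of a Binomial$(K,1/2)$ variable, where $K$ is the number of distinct positions chosen. For $n\ge2d$, the conditional probability that $K<d/2$ is exponentially small in $d$. Hence, with an absolute constant $C$,
\[
 \varepsilon(n)\le Ce^{-n/d}d^{-1/2},\qquad n\ge2d.
\]
The hypothesis of Theorem \ref{t-dichotomy} thus holds with $n=C'd$, for a large absolute constant $C'$. The chain has diameter $d$, second eigenvalue $1-1/d$ and mixing time $(\frac12+o(1))d\log d$; see \cite[Chapter 18]{LP17}.
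\end{ex}

\begin{thebibliography}{9}

\bibitem{B99}
P.~Billingsley, \emph{Convergence of probability measures}, 2nd ed., Wiley, New York, 1999.

\bibitem{EO18}
A.~Erschler and N.~Ozawa, \emph{Finite-dimensional representations constructed from random walks}, Comment. Math. Helv. \textbf{93} (2018), 555--586.

\bibitem{G26}
A.~Gournay, \emph{Entropy, isoperimetry and the total variation profile of random walks}, arXiv:2610.16834, 2026.

\bibitem{HL24}
T.~Hutchcroft and I.~M. Lopez, \emph{A relation between isoperimetry and total variation decay with applications to graphs of non-negative Ollivier--Ricci curvature}, preprint, 2024.

\bibitem{KV83}
V.~A. Kaimanovich and A.~M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{LP13}
J.~R. Lee and Y.~Peres, \emph{Harmonic maps on amenable graphs and a diffusive lower bound for random walks}, Ann. Probab. \textbf{41} (2013), 3392--3419.

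\bibitem{LP17}
D.~A. Levin and Y.~Peres, \emph{Markov chains and mixing times}, 2nd ed., American Mathematical Society, Providence, RI, 2017.

\bibitem{MS23}
F.~M\"unch and J.~Salez, \emph{Mixing time and expansion of non-negatively curved Markov chains}, J. \'Ec. polytech. Math. \textbf{10} (2023), 575--590.

\bibitem{O09}
Y.~Ollivier, \emph{Ricci curvature of Markov chains on metric spaces}, J. Funct. Anal. \textbf{256} (2009), 810--864.

\end{thebibliography}

\end{document}
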